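\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=32mm]{geometry}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{question}[proposition]{Question}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Pin}{\mathrm{Pin}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sm}{\setminus}

\begin{document}
\title{Topologically isotopic surfaces are smoothly stably isotopic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that topologically isotopic smooth surfaces in a smooth $4$-manifold always become smoothly isotopic after connected sum with enough copies of $S^2\times S^2$. No condition is placed on the fundamental group, on homology classes, or on orientability. This answers a question of Galvin, Orson and Powell. We also show that the corresponding statement for diffeomorphisms is false, which answers a question of Orson, Powell and Randal-Williams.
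\end{abstract}
\maketitle

\section{Introduction}

To \emph{stabilise} a smooth $4$-manifold is to form its connected sum with finitely many copies of $S^2\times S^2$. Many differences between the smooth and topological categories do not survive this operation. For example, by Wall \cite{Wal64b} and Gompf \cite{Gom84}, homeomorphic compact orientable smooth $4$-manifolds have diffeomorphic stabilisations. Differences detected by Rochlin's theorem can survive, as Kreck's nonorientable examples show \cite{Kre84}. Galvin, Orson and Powell asked which behaviour occurs for surfaces.

\begin{question}[{\cite[Question~1.1]{GOP26}}]\label{q}
Must two topologically isotopic smooth surfaces in a $4$-manifold $X$ become smoothly isotopic after stabilising $X$ away from them?
\end{question}

Galvin \cite[Theorem~1.2]{Gal24} showed that they must when $X$ is simply connected. For compact orientable $X$, the main theorem of \cite{GOP26} gives the same answer in two situations. In the first, each component of the surface has zero intersection with all of $H_2(X;\Z/2)$. In the second, $\pi=\pi_1(X)$ satisfies three conditions: $H_1(\pi;\Z)$ has no $2$-torsion, $\mathrm{Wh}_2(\pi)=0$, and the assembly map component $H_2(\pi;\Z_{(2)})\to L_6(\Z\pi)_{(2)}$ vanishes. More recently, Cha and Kim \cite{CK26} showed that no stabilisation is needed for connected surfaces in an orientable $X$ with a geometric dual in $\partial X$. In the other direction, Galvin and Kasprowski \cite{GK26} found surfaces in nonorientable $4$-manifolds that are related by an ambient homeomorphism, but by no diffeomorphism of any stabilisation. They record Question~\ref{q} as open. We answer it in full.

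\begin{thmx}\label{thm:A}
Let $X$ be a connected smooth $4$-manifold, and let $\Sigma_1,\Sigma_2\subseteq X$ be smooth, compact, proper surfaces that are topologically isotopic rel.\ boundary. Then they are smoothly isotopic rel.\ boundary in some stabilisation of $X$. The same holds for parametrised surfaces, that is, for smooth proper embeddings $f,f'\colon\Sigma\to X$.
\end{thmx}

The manifold $X$ may be nonorientable or noncompact, and the surfaces may be nonorientable or disconnected. Together with stable existence of smoothings, due to Cha and Kim \cite[Theorem~D]{CK25} in the oriented case, this gives the following.

\begin{corollary}\label{cor}
Let $\Sigma\subseteq X$ be a compact, proper, locally flat surface, smooth near its boundary. In some stabilisation of $X$, it is topologically isotopic to a smooth surface. Any two such smooth surfaces in the same stabilisation are smoothly isotopic in a further stabilisation.
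\end{corollary}

\begin{remark}
We obtain no bound on the number of stabilisations. Hayden, Kang and Mukherjee \cite{HKM23} showed that one is not always enough.
\end{remark}

Orson, Powell and Randal-Williams asked the parallel question for diffeomorphisms of closed $4$-manifolds \cite[Question~1.1]{OPRW25}. They answered it positively for the groups $\pi$ described above, and negatively when isotopy is replaced by pseudo-isotopy. Our second result shows that the answer to their question is negative, and that Theorem~\ref{thm:A} does not extend to submanifolds of higher dimension. A \emph{stabilisation} of a diffeomorphism is obtained by smoothly isotoping it to be the identity on some balls, stabilising in those balls, and extending by the identity.

\begin{thmx}\label{thm:B}
Let $X_0=(S^2\times S^2)/(u,v)\sim(-u,-v)$, and let $X$ be the closed orientable manifold $X_0\#2K3\#2(S^2\times S^2)$. There is a diffeomorphism $g$ of $X$, topologically isotopic to the identity, with the following properties.
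\begin{enumerate}[label=(\roman*)]
\item No stabilisation of $g$ is smoothly isotopic, or even smoothly pseudo-isotopic, to a stabilisation of the identity.
\item For the hypersurface $Y=(S^1\times S^2)/{\sim}$, the topologically isotopic submanifolds $Y$ and $g(Y)$ are not smoothly isotopic in any stabilisation of $X$.
\end{enumerate}
\end{thmx}

Konno, Mukherjee and Taniguchi \cite{KMT22} had earlier found exotic separating hypersurfaces that survive stabilisation. The hypersurface in (ii) is one-sided and has connected complement, and the stabilisations may be placed anywhere off $Y\cup g(Y)$.

\subsection*{Outline of the proof}
\begin{itemize}[leftmargin=*]
\item In Section~\ref{s:local}, we recall the known case in which the surfaces differ only inside a stabilised ball.
\item In Section~\ref{s:smoothing}, we show that part of a locally flat surface can be stably smoothed inside a prescribed open set.
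\item In Section~\ref{s:chains}, we introduce chains of surfaces in which consecutive terms differ inside a stabilised ball, and give two ways to modify a chain.
\item In Section~\ref{s:proof}, we prove Theorem~\ref{thm:A} by induction on the length of a chain.
\item In Section~\ref{s:example}, we prove Theorem~\ref{thm:B}.
\end{itemize}

\subsection*{Discussion of the proof}
The hypotheses in \cite{GOP26} are needed to smooth a pseudo-isotopy of the whole of $X$. By Theorem~\ref{thm:B}, there is a real obstruction to doing so. We instead cut the isotopy into steps supported in balls, where the simply connected theory applies. The difficulty is that the intermediate surfaces are then only locally flat.

The key observation is that the first intermediate surface can fail to be smooth only at points that are moved both by the first step and by some later step, because the two ends of the chain are smooth. A smoothing near such a point can be absorbed into the first step and undone during the later step. The first intermediate surface thus becomes smooth while the number of steps stays the same. We can then remove the first step and induct.

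\subsubsection*{Conventions}
\begin{itemize}[leftmargin=*]
\item We write $W_k$ for the connected sum of $k$ copies of $S^2\times S^2$. Throughout, $M$ is a connected smooth $4$-manifold and $\Sigma$ is a compact smooth surface.
\item An \emph{embedding} $f\colon\Sigma\to M$ is locally flat, satisfies $f^{-1}(\partial M)=\partial\Sigma$, and is smooth and transverse to $\partial M$ near $\partial\Sigma$. It is \emph{smooth near} $C\subseteq\Sigma$ if it restricts to a smooth embedding of a neighbourhood of $C$.
\item Isotopies are ambient and have compact support in the interior. Collars and the isotopy extension theorem \cite{EK71} allow us to pass between this notion and isotopy rel.\ boundary, and we do so without comment.
\end{itemize}

\section{Stable isotopy inside a stabilised ball}\label{s:local}

In this section we fix the meaning of stable isotopy and record the local case of Theorem~\ref{thm:A}. The latter is Galvin's theorem \cite[Theorem~1.2]{Gal24}, in a parametrised form.

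\begin{definition}
For smooth embeddings $f,f'\colon\Sigma\to M$, write $f\sim f'$ if they are smoothly isotopic after stabilising $M$ in balls disjoint from both images.
\end{definition}

\begin{lemma}\label{lem:sim}
The relation $\sim$ is an equivalence relation. If $M'$ is a stabilisation of $M$ away from $f$ and $f'$, then $f\sim f'$ in $M'$ if and only if $f\sim f'$ in $M$.
\end{lemma}

\begin{proof}
The complement of finitely many smooth surfaces is connected. So any family of balls in it can be carried to any other of the same size, up to reflections, by a diffeomorphism fixing the surfaces. Reflections extend over the punctured $S^2\times S^2$. Hence only the number of summands matters, and not their position. The track of a smooth isotopy of a surface is closed and nowhere dense, so the isotopy persists when this number is increased. Both claims follow; for transitivity, stabilise away from all three surfaces.
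\end{proof}

We use three known results. The topological part of the first is due to Perron \cite{Per86} and Quinn \cite{Qui86}, with a correction in \cite{GGHKP23}; see \cite[Corollary~C]{OP25} for this form. For the smooth part see \cite{Kre79,Qui86,Sae06}, or the case of the trivial group in \cite[Corollary~E]{OPRW25}.

\begin{theorem}\label{thm:PQ}
Let $P$ be a compact, simply connected topological $4$-manifold with boundary $S^3$. A homeomorphism of $P$ that is the identity on $\partial P$ and on $H_2(P)$ is topologically isotopic to the identity rel.\ boundary. If it is a diffeomorphism of $P=D^4\#W_k$, then it has a stabilisation that is smoothly isotopic to the identity rel.\ boundary.
\end{theorem}

\begin{theorem}[{\cite[Section~9.3]{FQ90}}]\label{thm:normal}
A locally flat surface in a $4$-manifold has a normal vector bundle, which may be chosen to extend one given near a closed subset. The extension is unique up to an ambient isotopy fixing the surface and a neighbourhood of that subset.
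\end{theorem}

\begin{theorem}[{\cite[Lemma~4.3]{GOP26}}]\label{thm:GOP}
Let $P$ be a compact, orientable, smooth $4$-manifold with smooth proper surfaces $S,S'$. Let $F$ be a homeomorphism of $P$, topologically isotopic to the identity rel.\ boundary, that restricts to a diffeomorphism of closed tubular neighbourhoods $(\overline{\nu}S,S)\to(\overline{\nu}S',S')$. Then, for some $k$, there is a diffeomorphism of $P\#W_k$ that agrees with $F$ on $\overline{\nu}S$ and is topologically pseudo-isotopic to the identity rel.\ boundary.
\end{theorem}

We need Theorem~\ref{thm:GOP} only when $P$ is a stabilised ball.

\begin{definition}
A \emph{block} in $M$ is a smooth submanifold $P\subseteq\mathring M$ diffeomorphic to $D^4\#W_k$ for some $k\geq0$. Let $\cH(P)$ be the group of homeomorphisms of $M$ that have compact support in $\mathring P$ and induce the identity on $H_2(P)$.
\end{definition}

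\begin{proposition}\label{prop:local}
Let $P$ be a block and let $h\in\cH(P)$. If $f$ and $hf$ are smooth embeddings, then $f\sim hf$.
\end{proposition}

\begin{proof}
Shrink $P$ slightly so that $\partial P$ is transverse to $f$. Replace $M$ by $P$ and $\Sigma$ by $f^{-1}(P)$. By Theorem~\ref{thm:PQ}, $h$ is topologically isotopic to the identity. By Theorem~\ref{thm:normal} we may isotope $h$, without changing $hf$, until it is a bundle isomorphism between smooth tubular neighbourhoods of the two surfaces. This isomorphism covers a diffeomorphism, so a further fibrewise isotopy makes it smooth (compare \cite[Lemma~5.3]{Gal24}).

Theorem~\ref{thm:GOP} now gives a diffeomorphism $G$ of $P\#W_k$ that is the identity on the boundary and on $H_2$, with $Gf=hf$. By Theorem~\ref{thm:PQ}, $G$ is smoothly isotopic to some $G'$ that fixes a ball and whose stabilisation in that ball is smoothly isotopic to the identity. Move $f$ off this ball by a smooth isotopy, to get $f'$. Then $f\sim f'\sim G'f'\sim Gf=hf$ in $P\#W_k$, and Lemma~\ref{lem:sim} completes the proof.
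\end{proof}

\section{Smoothing part of a surface after stabilising}\label{s:smoothing}

In this section we derive a relative form of the Cha--Kim smoothing theorem, with control over the support and over the position of the stabilisations. The inputs are Quinn's smoothing of $0$- and $1$-handles and the Cha--Kim theorem for discs.

\begin{theorem}[{\cite[Section~2.2]{Qui82}, \cite[Section~8.1]{FQ90}}]\label{thm:Quinn}
Let $k\in\{0,1\}$, and let $e$ be a homeomorphism from $D^k\times\R^{4-k}$ to a smooth manifold that is a diffeomorphism near the boundary. Then $e$ is isotopic, with compact support in the interior, to a homeomorphism that is a diffeomorphism near $D^k\times\{0\}$.
\end{theorem}

\begin{theorem}[{\cite[Theorem~D]{CK25}}]\label{thm:CK}
Let $N$ be a connected, oriented, smooth $4$-manifold. A proper locally flat disc in $N$, smooth near its boundary, is topologically isotopic rel.\ boundary to a smooth disc in some stabilisation of $N$ formed away from the disc.
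\end{theorem}

A homeomorphism of $D^2$ that is a diffeomorphism near the boundary is isotopic rel.\ boundary to a diffeomorphism. So Theorem~\ref{thm:CK} also holds for parametrised discs.

\begin{proposition}\label{prop:smooth}
Let $f\colon\Sigma\to M$ be an embedding, let $C\subseteq\Sigma$ be closed, and let $O\subseteq\mathring M$ be open. Suppose that $f$ is smooth near $C\sm f^{-1}(O)$. Let $K$ be the compact set of points of $C$ near which $f$ is not smooth. Let $\mathcal B$ be a finite family of disjoint smooth balls in $O\sm f(\Sigma)$, with one in each component of $O$ that meets $f(K)$.

Then, after stabilising in the balls of $\mathcal B$, there is a topological isotopy $g_t$, compactly supported in the stabilised $O$, such that $g_1f$ is smooth near $C$.
\end{proposition}

\begin{proof}
Discard the components of $O$ that miss $f(K)$. Let $U\subseteq\Sigma$ be the open set on which $f$ is smooth, so that $C\subseteq U\cup f^{-1}(O)$. Choose a smooth triangulation of $\Sigma$ so fine that each closed simplex meeting $C$ lies in $U$ or in $f^{-1}(O)$. Let $L$ be the subcomplex generated by these simplices, and let $L_0$ consist of the simplices of $L$ contained in $U$. Every other simplex of $L$ lies in $f^{-1}(O)$, and this remains true as $f$ is changed by isotopies supported in $O$. We make $f$ smooth near these other simplices in order of increasing dimension.

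Let $\tau$ be such a simplex, of dimension $k$. Suppose that $f$ is smooth near the subcomplex $L'\supseteq L_0\cup\partial\tau$ already treated. Choose a smooth $k$-disc $\tau'\subseteq\mathring\tau$ such that $f$ is smooth near the closure of $\tau\sm\tau'$. Thicken $\tau'$ to a smooth chart $c\colon D^k\times\R^{2-k}\to f^{-1}(O)\sm L'$ with $c^{-1}(\tau)=D^k\times\{0\}$, so thin that $f$ is smooth near the boundary of the chart. By Theorem~\ref{thm:normal}, $fc$ extends to a topological embedding
\[
e_\tau\colon D^k\times\R^{2-k}\times\R^2\longrightarrow O
\]
that is a smooth embedding near the boundary. After shrinking the fibres, its image misses $\mathcal B$ and meets $f(\Sigma)$ only in the image of $fc$.

If $k\leq1$, apply Theorem~\ref{thm:Quinn} to $e_\tau$. This gives an isotopy of $M$, supported in the interior of the image of $e_\tau$, after which $f$ is smooth near $L'\cup\tau$. These isotopies avoid $\mathcal B$, so they extend over any stabilisation performed there.

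We treat all the $2$-simplices at once, choosing the $e_\tau$ to have disjoint images. The image of $e_\tau$ is a smooth orientable manifold with boundary. In it, choose a compact, connected, smooth neighbourhood $N_\tau$ of $f(\tau')$, with corners rounded. Then $N_\tau\cap f(\Sigma)=f(\tau')$ is a proper disc in $N_\tau$, smooth near its boundary. By Theorem~\ref{thm:CK}, after stabilising $N_\tau$ there is an isotopy supported in its interior that makes $f|_{\tau'}$ smooth. The resulting embedding is smooth near $L\supseteq C$.

It remains to reposition the stabilisations. A locally flat surface does not separate any component of $O$. Hence a diffeomorphism with compact support in $O\sm f(\Sigma)$ carries the balls used to stabilise the $N_\tau$ into the balls of $\mathcal B$. Conjugate the last isotopy by this diffeomorphism.
\end{proof}

\section{Modifying a chain of surfaces}\label{s:chains}

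In this section we describe the result of cutting an isotopy into local steps. We then show how to stabilise all the steps at once, and how to insert a correction into them.

\begin{definition}
A \emph{chain} of length $n\geq1$ in $M$ consists of embeddings $f_0,\dots,f_n\colon\Sigma\to M$, blocks $P_1,\dots,P_n$, and homeomorphisms $h_i\in\cH(P_i)$, such that $f_i=h_if_{i-1}$ and the \emph{ends} $f_0$ and $f_n$ are smooth.
\end{definition}

Given a chain, put $H_1=\Id$ and $H_i=h_i\cdots h_2$ for $i\geq2$, so that $f_i=H_if_1$. For $1\leq i\leq n$, define open sets
\[
V_i=H_i^{-1}(\mathring P_i)\subseteq M,\qquad A_i=f_1^{-1}(V_i)=f_i^{-1}(\mathring P_i)\subseteq\Sigma.
\]
As $h_i$ preserves $P_i$, we also have $V_i=H_{i-1}^{-1}(\mathring P_i)$ for $i\geq2$. The frontier of $V_i$ is a topological $3$-sphere, so it is nowhere dense. Since $h_i$ has compact support in $\mathring P_i$,
\begin{equation}\label{eq:agree}
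f_i=f_{i-1}\quad\text{near }\Sigma\sm A_i.
\end{equation}

\begin{lemma}\label{lem:room}
Let $Z\subseteq\mathring M$ be a finite set disjoint from $f_1(\Sigma)$ and from the frontiers of the $V_i$. There is a chain of the same length, with the same $f_1$ and the same sets $V_i$, in which every $h_i$ is the identity near $Z$. Its ends are smoothly isotopic to those of the given chain.
\end{lemma}

\begin{proof}
First let $P$ be a block with $Z\cap\partial P=\emptyset$, and let $h\in\cH(P)$. By the case $k=0$ of Theorem~\ref{thm:Quinn}, there is a homeomorphism $\theta$, supported in arbitrarily small disjoint balls about the points of $Z\cap P$, such that $h\theta$ is a diffeomorphism near $Z$. It preserves the orientation of $P$. By the disc theorem there is a diffeomorphism $\psi$, smoothly isotopic to the identity with support in $\mathring P$, such that $\psi h\theta$ is the identity near $Z$. Note that $\psi h\theta\in\cH(P)$. Below, we always take the small balls to miss $f_1(\Sigma)$ and the frontiers of the $V_l$. Then $\theta f_1=f_1$ and $\theta(V_l)=V_l$ for all $l$.

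Apply this to $h_1^{-1}$. Replace $h_1$ by $(\psi h_1^{-1}\theta)^{-1}$ and $f_0$ by $\psi f_0$. Nothing else changes.

Now let $i\geq2$, and suppose that $h_1,\dots,h_{i-1}$ are the identity near $Z$. Then so is $H_{i-1}$, and hence $Z\cap\partial P_i=\emptyset$. Choose $\psi$ and $\theta$ for $h_i$, with $\theta$ supported where $H_{i-1}$ is the identity. Make the replacements
\[
h_i\mapsto\psi h_i\theta,\qquad f_l\mapsto\psi f_l\quad(l\geq i),\qquad (P_l,h_l)\mapsto(\psi(P_l),\psi h_l\psi^{-1})\quad(l>i).
\]
The result is a chain. For $l\geq i$, the map $H_l$ has become $\psi H_l\theta$ and the block $P_l$ has become $\psi(P_l)$, so $V_l$ has become $\theta^{-1}(V_l)=V_l$. The last embedding has changed by a smooth isotopy. Continue until $i=n$.
\end{proof}

After applying Lemma~\ref{lem:room}, choose small balls about the points of $Z$ that are fixed pointwise by every $h_i$. We may assume that they miss every $f_i(\Sigma)$ and every $\partial P_i$. We can then \emph{stabilise the chain} in these balls, as often as we like, by extending each $h_i$ by the identity. Each block is replaced by a stabilisation of itself, which is again a block, and the extended $h_i$ is the identity on its second homology. The sets $V_i$ are replaced by their stabilisations, and the sets $A_i$ do not change. By Lemma~\ref{lem:sim}, none of this affects whether the ends are related by $\sim$.

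\begin{lemma}\label{lem:insert}
Let $2\leq j\leq n$, and let $g$ be the end of a topological isotopy compactly supported in $V_1\cap V_j$. There is a chain of length $n$ in which $f_1$ is replaced by $gf_1$, while $f_0$, and also $f_i$ and $A_i$ for all $i\geq j$, are unchanged.
\end{lemma}

\begin{proof}
Keep all the blocks, and make the replacements
\[
h_1\mapsto gh_1,\qquad f_i\mapsto H_igf_1\quad(1\leq i<j),\qquad h_j\mapsto h_j\circ(H_{j-1}g^{-1}H_{j-1}^{-1}).
\]
The map $g$ is isotopic to the identity with support in $V_1=\mathring P_1$. The map $H_{j-1}g^{-1}H_{j-1}^{-1}$ is isotopic to the identity with support in $H_{j-1}(V_j)=\mathring P_j$. So the new $h_1$ and $h_j$ lie in $\cH(P_1)$ and $\cH(P_j)$ respectively. The new $h_j$ sends $H_{j-1}gf_1$ to $h_jH_{j-1}f_1=f_j$, and the other relations are immediate. Finally, $A_i=f_i^{-1}(\mathring P_i)$ is unchanged for $i\geq j$.
\end{proof}

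\section{Completing the proof of Theorem~\ref{thm:A}}\label{s:proof}

\begin{proposition}\label{prop:chain}
The ends of any chain, in any $M$, satisfy $f_0\sim f_n$.
\end{proposition}

\begin{proof}
We induct on $n$. The case $n=1$ is Proposition~\ref{prop:local}, so let $n\geq2$. For $1\leq j\leq n$, consider the closed set
\[
C_j=\Sigma\sm(A_{j+1}\cup\dots\cup A_n).
\]
In particular $C_n=\Sigma$. We will arrange, for $j=1,\dots,n$ in turn, that $f_1$ is smooth near $C_j$. In doing so we only stabilise $M$ away from the ends, change the ends by smooth isotopies, and keep the length equal to $n$.

By \eqref{eq:agree}, $f_1=f_n$ near $C_1$, so the case $j=1$ already holds. Suppose that $j\geq2$ and that $f_1$ is smooth near $C_{j-1}$. By \eqref{eq:agree} again, $f_1=f_0$ is smooth near $\Sigma\sm A_1$. Put $O=V_1\cap V_j$. Then
\[
C_j\sm f_1^{-1}(O)=(C_j\sm A_1)\cup(C_j\sm A_j)=(C_j\sm A_1)\cup C_{j-1},
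\]
so $f_1$ is smooth near this set.

The points of $C_j$ near which $f_1$ is not smooth form a compact set, whose image meets only finitely many components of $O$. Choose a point in each of these components, off $f_1(\Sigma)$ and off the frontiers of the $V_i$. Apply Lemma~\ref{lem:room} to these points; this changes none of $f_1$, $O$ and $C_j$. Let $\mathcal B$ be a family of small balls in $O$ about the points, in which the chain can be stabilised.

Apply Proposition~\ref{prop:smooth} to $f_1$, $C_j$, $O$ and $\mathcal B$, and stabilise the chain accordingly. We obtain an isotopy, compactly supported in the stabilised $V_1\cap V_j$, whose end $g$ makes $gf_1$ smooth near $C_j$. Lemma~\ref{lem:insert} replaces $f_1$ by $gf_1$ and leaves $C_j$ unchanged. This completes step $j$.

After step $n$, the embedding $f_1$ is smooth. Then $f_0\sim f_1$ by Proposition~\ref{prop:local}. Moreover $f_1,\dots,f_n$ is a chain of length $n-1$, so $f_1\sim f_n$ by induction. By Lemma~\ref{lem:sim}, the ends of the original chain are related by $\sim$.
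\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $f$ and $f'$ be smooth embeddings with $f'=hf$, where $h$ is the end of a topological isotopy compactly supported in $\mathring X$. By the fragmentation theorem of Edwards and Kirby \cite[Corollary~1.3]{EK71}, we can write $h=h_n\cdots h_1$ with each $h_i$ supported in the interior of a smooth ball $P_i\subseteq\mathring X$. A ball is a block, and $h_i\in\cH(P_i)$. So the embeddings $h_i\cdots h_1f$ form a chain from $f$ to $f'$, and Proposition~\ref{prop:chain} gives $f\sim f'$.

For unparametrised surfaces, the given isotopy ends in a homeomorphism $\Sigma_1\to\Sigma_2$. This is isotopic rel.\ boundary to a diffeomorphism, and that isotopy extends over a tubular neighbourhood of $\Sigma_2$. Apply the parametrised statement to this diffeomorphism and the inclusion of $\Sigma_1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
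Existence is Proposition~\ref{prop:smooth} with $C=\Sigma$ and $O=\mathring X$. Uniqueness is Theorem~\ref{thm:A}, applied in the stabilisation.
\end{proof}

\section{A diffeomorphism that remains exotic in every stabilisation}\label{s:example}

In this section we prove Theorem~\ref{thm:B}. As in Kreck's stably exotic $4$-manifolds \cite{Kre84}, the source of the example is that $K3$ contains two copies of the $E_8$ manifold topologically, while it is nonzero in smooth $\Pin^+$ bordism.

The manifold $X_0$ is the sphere bundle of $3\lambda$, where $\lambda$ is the tautological line bundle over $\R P^2$. Its tangent bundle is stably the pullback of $6\lambda$, and $H^*(\R P^2;\Z/2)$ injects into its cohomology. Hence $X_0$ is orientable, $\pi_1(X_0)=\Z/2$, and $w_2(X_0)=x^2\neq0$, where $x$ generates $H^1(X_0;\Z/2)$. Put $K=K3\#W_1$, so that $X=X_0\#K\#K$.

\subsection{Constructing the diffeomorphism}
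Choose a ball $D\subseteq X_0\sm Y$ with oriented Euclidean coordinates. In its interior choose disjoint round balls $D_1,D_2$, and then disjoint round balls $B_1,B_2\subseteq\mathring D_1$ and $B_3,B_4\subseteq\mathring D_2$. Form $X$ by summing with $K$ in $D_1$ and in $D_2$, and let $R=D\#K\#K\subseteq X$.

Let $Q$ be the closed, simply connected topological $4$-manifold whose intersection form is the sum of $-E_8$ and two hyperbolic planes. By Freedman's classification \cite{Fre82}, $K$ is homeomorphic to $Q\#Q$. We may therefore identify $X$ topologically with the result of replacing each $B_i$ by a punctured $Q$, using the identity outside $D_1\cup D_2$.

Consider the space of unordered quadruples of disjoint, orientation-preserving smooth embeddings $D^4\to X_0$. By general position, its fundamental group is $\Gamma^4\rtimes S_4$, where $\Gamma$ is the fundamental group of the oriented frame bundle of $X_0$, and $S_4$ is represented by loops within $D$. A loop extends to an isotopy of $X_0$ whose end permutes the parametrised balls $B_i$. This end extends over the copies of $Q$ by identity maps. We obtain a homomorphism
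\[
\rho\colon\Gamma^4\rtimes S_4\longrightarrow\pi_0\mathrm{Homeo}(X).
\]
Choose $\alpha\in\Gamma$ mapping to the generator of $\pi_1(X_0)$, and let $p_i$ be the image under $\rho$ of $\alpha$ in the $i$th factor. The $p_i$ commute, and conjugation by $\rho(S_4)$ permutes them. The element $\alpha^2$ comes from $\pi_1(\mathrm{SO}(4))$. So $p_i^2$ is represented by a homeomorphism supported in a punctured $Q$ and acting trivially on its homology. By Theorem~\ref{thm:PQ}, $p_i^2=1$.

Next, drag $D_1$ around a loop representing $\alpha$, by a smooth isotopy of $X_0$ supported in a regular neighbourhood of the union of $D_1$ and an arc, away from $D_2$. Its end $\kappa_0$ is the identity on $D_1\cup D_2$, so it extends by the identity to a \emph{diffeomorphism} $\kappa$ of $X$. The balls $B_1$ and $B_2$ each travel around $\alpha$, so the topological isotopy class of $\kappa$ is $p_1p_2$.

The images under $\rho$ of the transpositions $(23)$ and $(13)$ are represented by homeomorphisms supported in $\mathring R$. Wall \cite[Theorem~2]{Wal64a} proved that, for $N$ closed, smooth and simply connected with indefinite intersection form, every isometry of $H_2(N\#W_1)$ is induced by a diffeomorphism. This applies to $K\#K$, and we may take the diffeomorphism to fix a ball. By Theorem~\ref{thm:PQ}, the two classes are therefore represented by diffeomorphisms $d$ and $d'$ supported in $\mathring R$. Define the diffeomorphism
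\[
g=\kappa\circ(d\kappa d^{-1})\circ(d'\kappa d'^{-1}).
\]
Its topological isotopy class is $(p_1p_2)(p_1p_3)(p_3p_2)=p_1^2p_2^2p_3^2=1$. Thus $g$ is topologically isotopic to the identity.

\subsection{An invariant of mapping tori}
A \emph{twisted spin structure} on an oriented smooth manifold $T$ is a real line bundle $L$ together with a spin structure on the sum of $L\oplus L$ and the tangent bundle. Suppose that $T$ is a closed $5$-manifold, and let $V$ be the zero set of a transverse section of $L$. Then $L|_V\cong\det TV$, so $TV\oplus3\det TV$ has a spin structure. This is the same as a $\Pin^+$ structure on $V$. The class
\[
\mu(T)=[V]\in\Omega_4^{\Pin^+}
\]
is an additive bordism invariant of twisted spin $5$-manifolds. Such invariants are used in \cite{HS13} to classify $5$-manifolds. By Kirby and Taylor \cite[Section~5]{KT90}, $\Omega_4^{\Pin^+}\cong\Z/16$ and $[K3]=8$. Hence $[K]=8$, while $[W_1]=0$.

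Let $J$ be a closed, smooth, simply connected spin $4$-manifold. A \emph{fibre sum with $J$} replaces an embedded $S^1\times D^4\subseteq T$ by $S^1\times(J\sm\mathring D^4)$.

\begin{lemma}\label{lem:fibre}
Let $T'$ be a fibre sum of $T$ with $J$. Twisted spin structures on $T$ and on $T'$ correspond bijectively, and $\mu(T')=\mu(T)+\epsilon[J]$, where $\epsilon\in\{0,1\}$ is the value of $w_1(L)$ on the circle.
\end{lemma}

\begin{proof}
Both $D^4$ and $J\sm\mathring D^4$ are simply connected and spin. So a twisted spin structure on $S^1\times S^3$ extends uniquely over either filling, with $L$ pulled back from $S^1$. On the fillings, use a section pulled back from a section over $S^1$ with $\epsilon$ zeros. Then $V$ changes by connected sum with $\epsilon$ copies of $J$.
\end{proof}

Write $T_\phi$ for the mapping torus of a diffeomorphism $\phi$. The mapping torus of a stabilisation of $\phi$ is obtained from $T_\phi$ by fibre sums with $W_1$, and these do not change $\mu$.

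\begin{lemma}\label{lem:values}
Every twisted spin structure on $X\times S^1$ has $\mu=0$. Every twisted spin structure on $T_\kappa$ has $\mu=8$.
\end{lemma}

\begin{proof}
The manifold $X_0\times S^1$ is the boundary of a $D^3$-bundle over $\R P^2\times S^1$. Restriction to the boundary is bijective on $H^1(-;\Z/2)$ and injective on $H^2(-;\Z/2)$. So every twisted spin structure on $X_0\times S^1$ extends, and has $\mu=0$. As $X_0$ is not spin, its line bundle $L$ is nontrivial on $X_0$.

We obtain $X\times S^1$ from $X_0\times S^1$ by fibre sums with $K$ along two parallel circles. These contribute $0$ or $16$ to $\mu$. We obtain $T_\kappa$ from $T_{\kappa_0}\cong X_0\times S^1$ by fibre sums with $K$ along two circles whose homology classes differ by the generator of $H_1(X_0;\Z/2)$. Exactly one of them has $\epsilon=1$, so $\mu=8$.
\end{proof}

\begin{proposition}\label{prop:eight}
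Let $g'$ be a stabilisation of $g$. Each of the two line bundles on $T_{g'}$ that are nontrivial on the fibre belongs to a twisted spin structure with $\mu=8$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:fibre} we may assume that $g'=g$. Since $w_2(X)=x^2$, we can fix a twisted spin structure $(L,\mathfrak s)$ on $X$ with $w_1(L)=x$. An automorphism of $(X,L,\mathfrak s)$ determines a twisted spin structure on its mapping torus. The $X$-bundle over a pair of pants shows that $\mu$ is a homomorphism from the group of these automorphisms to $\Z/16$.

Each of $\kappa$, $d$ and $d'$ is the identity near some loop generating $\pi_1(X)$. Each lifts to $L$ so as to be the identity over that loop. The lift preserves $\mathfrak s$, because the two spin structures on $TX\oplus L\oplus L$ differ on the loop. So $\kappa$, $d$ and $d'$ lift to automorphisms. By Lemma~\ref{lem:values}, the resulting lift of $g$ has $\mu=3\cdot8=8\in\Z/16$.

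Multiplication by $-1$ on $L$ is a rotation on $L\oplus L$, so it lifts to an automorphism covering $\Id_X$. By Lemma~\ref{lem:values} this automorphism has $\mu=0$. Composing with it replaces the line bundle on $T_g$ by the other one, and does not change $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Smoothly pseudo-isotopic diffeomorphisms have diffeomorphic mapping tori. For a stabilisation of the identity, every twisted spin structure on the mapping torus has $\mu=0$, by Lemmas~\ref{lem:fibre} and~\ref{lem:values}. So Proposition~\ref{prop:eight} proves (i).

For (ii), suppose that $Y$ and $g(Y)$ are smoothly isotopic after stabilising in some balls disjoint from both. These balls and their preimages under $g$ lie in the connected manifold $X\sm Y$. After precomposing $g$ with an isotopy supported in $X\sm Y$, we may therefore assume that $g$ is the identity on the balls. The resulting stabilisation of $g$ is then smoothly isotopic to a diffeomorphism $\phi$ with $\phi(Y)=Y$.

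The mapping torus $V$ of $\phi|_Y$ is a hypersurface in $T_\phi$. It is the transverse zero set of a section of a line bundle, and this bundle is nontrivial on the fibre because $Y$ does not separate. By Proposition~\ref{prop:eight}, $V$ has a $\Pin^+$ structure with $[V]=8$.

Now $Y$ is the nonorientable $S^2$-bundle over $S^1$. Kim and Raymond \cite{KR90} proved that its mapping class group is generated by a reflection of the base and by the map that rotates the fibre once as one travels around the base. Both extend linearly over the associated $D^3$-bundle. Hence $V$ is the boundary of a $D^3$-bundle over a closed surface. As in Lemma~\ref{lem:values}, restriction to $V$ is bijective on $H^1(-;\Z/2)$ and injective on $H^2(-;\Z/2)$, so every $\Pin^+$ structure on $V$ extends. Thus $[V]=0$, a contradiction.
\end{proof}

\end{document}
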